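\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{The $C^*$--ISR Property for Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that a countably infinite linear group has the $C^*$--ISR property if
and only if it has trivial amenable radical or is simple. We also prove that
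every countable group with trivial amenable radical has the von Neumann ISR
property. For an arbitrary countable $C^*$--simple group, an invariant
$C^*$--subalgebra comes from a normal subgroup as soon as it is simple or is
generated by elements of the group ring.
\end{abstract}
\maketitle

\section{Introduction}
A countable discrete group $\Gamma$ acts by conjugation on $L(\Gamma)$ and on
$C_r^*(\Gamma)$, and each normal subgroup $N$ gives invariant subalgebras
$L(N)$ and $C_r^*(N)$. Following Amrutam and Jiang \cite{AJ23,AJ25}, one says
that $\Gamma$ has the \emph{ISR property} if $L(\Gamma)$ has no other invariant
von Neumann subalgebras, and the \emph{$C^*$--ISR property} if $C_r^*(\Gamma)$
has no other invariant $C^*$--subalgebras. Throughout, groups are countable and
subalgebras contain the unit.

The ISR property is known for higher-rank lattices \cite{KP23}, for
acylindrically hyperbolic groups with trivial amenable radical \cite{CDS23},
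for mixed identity-free groups \cite{AKP26}, and for several other families
\cite{JZ24,DJ24,AGHJ26}. The $C^*$--ISR property was proved for torsion-free
acylindrically hyperbolic groups in \cite{AJ25}, and for $\PSL_n(\Z)$,
$n\geq3$, by Amrutam \cite{Amr26}. The strongest result we know of is due to
Amrutam, Klisse and Pagliero \cite{AKP26}. It covers finite products of
\emph{inner $C^*$--selfless} groups, a class that contains the Zariski-dense
discrete subgroups of $\PSL_n(\R)$. An inner $C^*$--selfless group satisfies no
mixed identity, so this result does not reach $\PSp_4(\Z)$, for example.

In the other direction, an infinite group with the $C^*$--ISR property is
either $C^*$--simple or simple and amenable \cite[Theorem~1.4]{AJ25}. Our main
result is the converse for all linear groups.

\begin{theorem}\label{thm:main}
Let $k$ be any field and let $\Gamma\leq\GL_d(k)$ be countably infinite. Then
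$\Gamma$ has the $C^*$--ISR property if and only if $\Gamma$ has trivial
amenable radical or $\Gamma$ is simple.
\end{theorem}

This includes every lattice in a connected semisimple Lie group with trivial
centre and no compact factors. It also includes amenable groups such as
$\PSL_2(\overline{\mathbb F}_p)$; we know of no earlier infinite amenable
example. The proof passes through two theorems that do not assume linearity.

\begin{theorem}\label{thm:isr}
Every countable group with trivial amenable radical has the ISR property.
\end{theorem}

Call a subgroup $H\leq N$ \emph{ubiquitous} if for every finite $F\subseteq N$
there is a finite $T\subseteq N$ such that each conjugate of $H$ contains
$tFt^{-1}$ for some $t\in T$.

\begin{theorem}\label{thm:general}
Let $\Gamma$ be $C^*$--simple, let $A\subseteq C_r^*(\Gamma)$ be an invariant
$C^*$--subalgebra, and let $N\triangleleft\Gamma$ be generated by the Fourier
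supports of the elements of $A$. Then $A=C_r^*(N)$ in each of the following
cases.
\begin{enumerate}
\item[(a)] $A$ is simple.
\item[(b)] Every ubiquitous subgroup of $N$ is $C^*$--simple. This holds if $N$
is finitely generated, linear, or inner $C^*$--selfless.
\item[(c)] $A$ is generated by elements each of whose supports generates a
finitely generated subgroup, for instance by elements of $\CC[\Gamma]$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:sums}
The class of $C^*$--simple groups with the $C^*$--ISR property is closed under
countable direct sums. It contains every finitely generated $C^*$--simple group
that is simple or just infinite.
\end{corollary}

In particular we recover the $C^*$--ISR property for the groups of
\cite{AKP26}. We do not treat the relative and crossed product versions proved
there. We also do not decide whether \emph{every} $C^*$--simple group has the
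$C^*$--ISR property; see Remark~\ref{rem:open}. The method is explained in
Section~\ref{sec:strategy}.

\section{General strategy}\label{sec:strategy}
The proofs in \cite{AJ25,Amr26,AKP26} extract a group unitary from $A$ by
multiplying and averaging conjugates that are in general position. Such
conjugates need not be available. Let $u\in\PSp_4(\Z)$ be a transvection and
let $h$ be the image of a non-central involution of $\mathrm{Sp}_4(\Z)$. Every
vector $v$ is orthogonal to $hv$ for the symplectic form, so $xux^{-1}$
commutes with $hxux^{-1}h^{-1}$ for all $x$.

We work instead with the action of the group on the irreducible representations
of $A$. As in \cite{Amr26}, the von Neumann statement comes first, and reduces
the problem to a weakly dense invariant subalgebra of some $C_r^*(N)$.

Write $\lambda$ for the left regular representation, $\tau_0$ for the canonical
trace, $\alpha_g=\Ad\lambda(g)$, and $E_H$ for the canonical conditional
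expectation onto $C_r^*(H)$. The support $\Supp(a)$ is the set of $g$ with
$\tau_0(\lambda(g)^*a)\neq0$, and $\Supp(A)=\bigcup_{a\in A}\Supp(a)$. If
$A\subseteq C_r^*(N)$ is $N$--invariant and $\pi$ is an irreducible
representation of $A$, put
\[
 H_\pi=\{g\in N:\pi\circ\alpha_g\text{ is unitarily equivalent to }\pi\}.
\]
The family of these subgroups is closed under conjugation, since
$tH_\pi t^{-1}=H_{\pi\circ\alpha_{t^{-1}}}$.

\begin{proposition}\label{prop:strategy}
Let $N$ be $C^*$--simple and let $A\subseteq C_r^*(N)$ be $N$--invariant with
$A''=L(N)$. Then every $H_\pi$ is ubiquitous in $N$, and the following are
equivalent.
\begin{enumerate}
\item[(A)] $A=C_r^*(N)$.
\item[(B)] Every $H_\pi$ is $C^*$--simple.
\item[(C)] $A$ is simple.
\end{enumerate}
\end{proposition}

The proof uses two known theorems. The first is \emph{Powers averaging}, due to
Haagerup \cite{Haa16} and Kennedy \cite{Ken20}. If $N$ is $C^*$--simple, then
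for any finitely many $b\in C_r^*(N)$ and any $\varepsilon>0$ there are
$t_1,\ldots,t_n\in N$ with
$\|\frac1n\sum_i\alpha_{t_i}(b)-\tau_0(b)\|<\varepsilon$ for each of these $b$.

The second is \emph{Kishimoto's lemma} \cite[Lemma~3.2]{Kis81}. Let
$\beta_1,\ldots,\beta_n$ be outer automorphisms of a simple $C^*$--algebra $A$,
let $a_1,\ldots,a_n\in A$, and let $\varepsilon>0$. Then some positive $x\in A$
of norm one satisfies $\|xa_i\beta_i(x)\|<\varepsilon$ for all $i$.

In the next two lemmas, $N$ is any group and $A\subseteq C_r^*(N)$ is any
invariant subalgebra.

\begin{lemma}\label{lem:rho}
Let $\pi$ be an irreducible representation of $A$ and put $H=H_\pi$. There is a
nonzero unital representation $\rho_\pi$ of $C_r^*(H)$ such that
$\rho_\pi\circ E_H|_A$ is a multiple of $\pi$ and
\begin{equation}\label{eq:vanish}
 \rho_\pi\bigl(E_H(\lambda(g)^*a)\bigr)=0
 \qquad\text{for all }a\in A,\ g\in N\setminus H.
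\end{equation}
\end{lemma}
\begin{proof}
Choose a unital representation $\sigma$ of $C_r^*(N)$ whose restriction to $A$
contains $\pi$. Let $p\in\sigma(A)'$ be the projection onto the
$\pi$--isotypic subspace. The unitary $\sigma(\lambda(g))$ carries this subspace
onto the isotypic subspace of $\pi\circ\alpha_{g^{-1}}$. Hence it commutes with
$p$ if $g\in H$, and $p\sigma(\lambda(g))p=0$ if $g\notin H$.

Let $\rho_\pi$ be the restriction of $\sigma|_{C_r^*(H)}$ to the range of $p$.
Then $p\sigma(b)p=\rho_\pi(E_H(b))$ for $b=\lambda(g)$, and therefore for all
$b\in C_r^*(N)$. Both assertions follow, because $p$ commutes with $\sigma(A)$.
\end{proof}

Let $\Sigma_\pi$ be the set of states on $C_r^*(H_\pi)$ that vanish on
$\ker\rho_\pi$. It is nonempty, weak-* closed and invariant under conjugation
by $H_\pi$.

A \emph{weight} is a finitely supported function $w:N\to[0,\infty)$ with
$w(h^{-1})=w(h)$. Put $w_t(h)=w(t^{-1}ht)$ and
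$\lambda(w)=\sum_hw(h)\lambda(h)$. Since $\|\lambda(f)\|\leq\|\lambda(w)\|$
whenever $|f|\leq w$, every state $\omega$ on $C_r^*(N)$ satisfies
\begin{equation}\label{eq:modulus}
 \sum_hw(h)\,|\omega(\lambda(h))|\leq\|\lambda(w)\|.
\end{equation}

\begin{lemma}\label{lem:weight}
Let $L\leq N$ and let $F\subseteq\Supp(A\cap C_r^*(L))$ be finite. There is a
weight $w$ supported in $L\setminus\{e\}$ such that, whenever $t\in N$ and
$\pi$ satisfy $tFt^{-1}\not\subseteq H_\pi$,
\[
 \sum_{h\in H_\pi}w_t(h)\,|\omega(\lambda(h))|\geq1
 \qquad\text{for all }\omega\in\Sigma_\pi.
\]
\end{lemma}
\begin{proof}
For $g\in F$ choose $a_g\in A\cap C_r^*(L)$ with $\tau_0(\lambda(g)^*a_g)=1$.
Then $b_g=\lambda(g)^*a_g-1$ lies in $C_r^*(L)$ and has trace zero. So there is
a finitely supported function $f_g$ on $L\setminus\{e\}$ with
$\|b_g-\lambda(f_g)\|<1/2$. Let $w$ be a weight on $L\setminus\{e\}$ with
$w\geq2|f_g|$ for all $g\in F$.

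If $tgt^{-1}\notin H_\pi$ and $\omega\in\Sigma_\pi$, then \eqref{eq:vanish}
gives $\omega(E_{H_\pi}(\alpha_t(b_g)))=-1$. Hence
$|\omega(E_{H_\pi}(\alpha_t(\lambda(f_g))))|>1/2$, and the inequality follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strategy}]
Weak density gives $\Supp(A)=N$. Let $F\subseteq N$ be finite, and take $w$
from Lemma~\ref{lem:weight} with $L=N$. Since $w(e)=0$, Powers averaging gives
$t_1,\ldots,t_n$ with $\|\lambda(\sum_iw_{t_i})\|<n$. If some $H_\pi$ contained
none of the sets $t_iFt_i^{-1}$, then $\omega\circ E_{H_\pi}$, for
$\omega\in\Sigma_\pi$, would violate \eqref{eq:modulus} for the weight
$\sum_iw_{t_i}$. Thus every $H_\pi$ is ubiquitous.

If (A) holds, then $H_\pi=N$ for every $\pi$, which gives (B).

Assume (B). Then each $\rho_\pi$ is faithful, so \eqref{eq:vanish} gives
$\tau_0(\lambda(g)^*a)=0$ for all $a\in A$ and $g\notin H_\pi$. Hence
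$H_\pi=N$. Now $\rho_\pi|_A$ is a multiple of $\pi$, so $\pi$ is faithful. As
this holds for every irreducible $\pi$, the algebra $A$ is simple.

Assume (C) and fix $g\in N$. Choose $a\in A$ with $\tau_0(a\lambda(g))=1$. By
Powers averaging there are $a_i=\alpha_{t_i}(a)\in A$ and $g_i=t_igt_i^{-1}$
with
\[
 \Bigl\|\frac1n\sum_{i=1}^na_i\lambda(g_i)-1\Bigr\|<\frac12.
\]
Suppose that $\alpha_g|_A$ is outer. Then so is each $\alpha_{g_i}|_A$, and
Kishimoto's lemma gives a positive $x\in A$ of norm one with
$\|xa_i\lambda(g_i)x\|=\|xa_i\alpha_{g_i}(x)\|<1/2$ for all $i$. Multiplying
the displayed element by $x$ on both sides yields $\|x^2\|<1$, a contradiction.
So $\alpha_g|_A=\Ad v$ for a unitary $v\in A$. The element $v^*\lambda(g)$
commutes with $A''=L(N)$, which is a factor, and is therefore a scalar. Thus
$\lambda(g)\in A$, and (A) holds.
\end{proof}

To use the proposition we must prove Theorem~\ref{thm:isr} and control the
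subgroups $H_\pi$. For the first task we follow the approach of Jiang--Zhou
\cite{JZ24} and Dudko--Jiang \cite{DJ24}, which attaches to an invariant
subfactor two characters whose product is $\delta_e$. The new ingredient is
Proposition~\ref{prop:characters}. It handles such pairs by a Ramsey argument
and needs no classification of characters.

\section{Notation and Preliminaries}
\subsection{Notation}
We write $[a,b]=aba^{-1}b^{-1}$. The commutator subgroup of a group $G$ is
$G'$, and its amenable radical is $\Rad(G)$. A \emph{character} is a
conjugation-invariant positive definite function $\phi$ with $\phi(e)=1$. We
write $N_\phi$ for the normal subgroup generated by $\{g:\phi(g)\neq0\}$.

A $C^*$--simple group has trivial amenable radical. We also use the following
results.
\begin{enumerate}
\item[(R1)] If $K\triangleleft G$, then $G$ is $C^*$--simple if and only if $K$
and $C_G(K)$ are \cite[Theorem~1.4]{BKKO17}.
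\item[(R2)] A linear group with trivial amenable radical is $C^*$--simple
\cite{Poz08}, \cite[\S6]{BKKO17}.
\item[(R3)] Every invariant amenable von Neumann subalgebra of $L(G)$ is
contained in $L(\Rad(G))$ \cite[Theorem~A]{AHO25}.
\end{enumerate}

\subsection{Conjugation-invariant generating sets}
Part (1) of the next lemma is a form of Trofimov's theorem on bounded
automorphisms of graphs \cite{Tro84}. We give a proof based on the
rearrangement argument of Dietzmann's lemma.

\begin{lemma}\label{lem:cosets}
Let $G$ be generated by a conjugation-invariant set $X=X^{-1}$ containing $e$.
\begin{enumerate}
\item If $X$ meets only finitely many left cosets of $D\leq G$, then $G'\cap D$
has finite index in $G'$.
\item Let $\mathcal D_n$ be the family of subgroups $D\leq G$ such that $X$
meets at most $n$ left cosets of $D$. Then $D_n=\bigcap\mathcal D_n$ is normal
and $G'/(G'\cap D_n)$ is locally finite.
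\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $G$ act on $G/D$, with base point $o$. Suppose that $Z\subseteq G$ is
conjugation invariant and that $Zo=\{z_1o,\ldots,z_mo\}$ with $z_i\in Z$. Since
$Zgo=gZo$, induction gives
\begin{equation}\label{eq:words}
 Z^ro=\{z_{i_1}\cdots z_{i_r}o:1\leq i_1,\ldots,i_r\leq m\}.
\end{equation}
Taking $Z=X$, we see that the sets $X^ro$ are finite. They are $D$--invariant
and exhaust $G/D$. Hence every element of $G$ with a fixed point in $G/D$ has
only finite orbits.

Now let $Z$ be the set of elements of $X^2$ that have a fixed point. It is
symmetric and conjugation invariant, and $Zo$ is finite. Put
$K=\langle Z\rangle\triangleleft G$. Represent a point of $Z^ro$ as in
\eqref{eq:words} with $(i_1,\ldots,i_r)$ lexicographically least. If
$i_s>i_{s+1}$, write $z_{i_s}z_{i_{s+1}}=z_{i_{s+1}}z'$ with $z'\in Z$, and
apply \eqref{eq:words} to $z'z_{i_{s+2}}\cdots z_{i_r}o\in Z^{r-s}o$. This
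produces a smaller representative. So $i_1\leq\cdots\leq i_r$, and therefore
$Ko\subseteq\langle z_1\rangle\cdots\langle z_m\rangle o$. This set is finite,
because each $z_i$ has finite orbits.

If $x,x'\in X$ and $xo=x'o$, then $x^{-1}x'\in Z$. Thus $G/K$ is generated by a
finite conjugation-invariant set, so its centre has finite index. By Schur's
theorem $(G/K)'$ is finite. Hence $G'o$ is covered by finitely many translates
of $Ko$, and is finite.

(2) The family $\mathcal D_n$ is conjugation invariant and closed in
$\{0,1\}^G$. Let $L\leq G'$ be finitely generated. For $D\in\mathcal D_n$, the
group $L\cap D$ has finite index in $L$ by (1), and so is finitely generated.
The members of $\mathcal D_n$ containing $L\cap D$ therefore form a
neighbourhood of $D$. Finitely many such neighbourhoods cover $\mathcal D_n$,
so $L\cap D_n$ has finite index in $L$.
\end{proof}

\subsection{Characters with disjoint supports}
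\begin{lemma}\label{lem:ramsey}
Let $\phi,\psi$ be nonnegative characters of $\Gamma$ with $\phi\psi=\delta_e$,
and let $0<\varepsilon\leq1$. There is an integer $n$ with the following
property. If $\phi(x_i)\geq\varepsilon$ and $\psi(y_i)\geq\varepsilon$ for
$1\leq i\leq n$, then $[x_i^{-1}x_j,y_k^{-1}y_l]=e$ for some $i\neq j$ and
$k\neq l$.
\end{lemma}
\begin{proof}
Fix $m>2\varepsilon^{-4}$ and extend $\phi$ linearly to $\CC[\Gamma]$. Let
$(z_{ki})$ be an $m\times m$ array in $\Gamma$ with
$\phi(z_{ki})\geq\varepsilon$. Put $r_k=\frac1m\sum_iz_{ki}$ and
$s_{ij}=\frac1m\sum_kz_{ki}^{-1}z_{kj}$. By the Cauchy--Schwarz inequality,
\begin{align*}
 \frac1{m^4}\sum_{i,j,k,l}\phi(z_{ki}^{-1}z_{kj}z_{lj}^{-1}z_{li})
 &=\frac1{m^2}\sum_{i,j}\phi(s_{ij}s_{ij}^*)
 \geq\Bigl(\frac1{m^2}\sum_{i,j}\phi(s_{ij})\Bigr)^2\\
 &=\Bigl(\frac1m\sum_k\phi(r_k^*r_k)\Bigr)^2\geq\varepsilon^4.
\end{align*}
The terms with $i=j$ or $k=l$ contribute at most $2/m$ to the left side. So
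some term with $i\neq j$ and $k\neq l$ is positive.

Put $c_{ijkl}=[x_i^{-1}x_j,y_k^{-1}y_l]$. For $z_{ki}=y_kx_iy_k^{-1}$ one has
$z_{ki}^{-1}z_{kj}z_{lj}^{-1}z_{li}=y_kc_{ijkl}y_k^{-1}$. Thus, for any index
sets $I,J$ of size $m$, there are $i\neq j$ in $I$ and $k\neq l$ in $J$ with
$\phi(c_{ijkl})>0$. Exchanging the roles of the two sequences replaces
$c_{ijkl}$ by its inverse, so the same statement holds for $\psi$.

Exchanging $i$ with $j$, or $k$ with $l$, replaces $c_{ijkl}$ by a conjugate of
its inverse. We may therefore colour the pair $(\{i,j\},\{k,l\})$ according to
whether $\phi(c_{ijkl})$ vanishes. By the product Ramsey theorem
\cite[\S5.1]{GRS90}, if $n$ is large in terms of $m$, there are $I,J$ of size
$m$ such that $\binom I2\times\binom J2$ is monochromatic. By the preceding
paragraph, $\phi$ is positive on all the corresponding commutators and $\psi$
is positive on at least one. That commutator equals $e$.
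\end{proof}

\begin{proposition}\label{prop:characters}
Suppose that $\Rad(\Gamma)=\{e\}$, or that $\Gamma$ is infinite and simple. If
$\phi,\psi$ are characters with $\phi\psi=\delta_e$, then
$N_\phi\cap N_\psi=\{e\}$.
\end{proposition}
\begin{proof}
Replacing $\phi,\psi$ by $|\phi|^2,|\psi|^2$, we may assume that they are
nonnegative. Fix $0<\varepsilon\leq1$, and put $X=\{\phi\geq\varepsilon\}$ and
$Y=\{\psi\geq\varepsilon\}$. These sets are symmetric, conjugation invariant
and contain $e$. The groups $G_1=\langle X\rangle$ and $G_2=\langle Y\rangle$
increase to $N_\phi$ and $N_\psi$ as $\varepsilon\to0$. So it suffices to show
that $G_1\cap G_2=\{e\}$. Take $n$ from Lemma~\ref{lem:ramsey}.

For an ultrafilter $\mathcal V$ on $Y$, let $D_{\mathcal V}$ be the subgroup of
those $g\in\Gamma$ for which $y\mapsto ygy^{-1}$ is constant on some member of
$\mathcal V$. We claim that $X$ meets fewer than $n$ left cosets of
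$D_{\mathcal V}$. Otherwise there are $x_1,\ldots,x_n\in X$ with
$a_{ij}=x_i^{-1}x_j\notin D_{\mathcal V}$ for all $i\neq j$. No fibre of any of
the maps $y\mapsto ya_{ij}y^{-1}$ belongs to $\mathcal V$, so finitely many
fibres cannot cover $Y$. We can thus choose $y_1,\ldots,y_n\in Y$ successively
so that $y_ka_{ij}y_k^{-1}\neq y_la_{ij}y_l^{-1}$ whenever $i\neq j$ and
$k\neq l$. This says that $[a_{ij},y_k^{-1}y_l]\neq e$, contrary to
Lemma~\ref{lem:ramsey}. The claim is proved.

Intersecting over all ultrafilters on $Y$, we obtain the normal subgroup
\[
 M=\bigcap_{\mathcal V}D_{\mathcal V}
 =\bigl\{g\in\Gamma:\{ygy^{-1}:y\in Y\}\text{ is finite}\bigr\}.
\]
By the claim and Lemma~\ref{lem:cosets}(2), the group $G_1'/(G_1'\cap M)$ is
locally finite. If $g\in M$, then $Y$ meets finitely many left cosets of
$C_{G_2}(g)$. By Lemma~\ref{lem:cosets}(1), $g$ has finitely many
$G_2'$--conjugates. Hence all conjugacy classes of $M\cap G_2'$ are finite, and
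this group is amenable. It follows that $G_1'\cap G_2'$ is amenable. It
contains $(G_1\cap G_2)'$, so $G_1\cap G_2$ is an amenable normal subgroup of
$\Gamma$. This settles the case $\Rad(\Gamma)=\{e\}$.

Suppose that $\Gamma$ is infinite and simple and that $G_1\cap G_2\neq\{e\}$.
Then $G_1'=G_2'=\Gamma$. Each $D_{\mathcal V}$ has finite index by
Lemma~\ref{lem:cosets}(1), so it equals $\Gamma$. Thus $M=\Gamma$ and all
conjugacy classes of $\Gamma$ are finite, which is impossible in an infinite
simple group.
\end{proof}

\subsection{Linear groups}
By the Tits alternative \cite{Tit72}, an amenable linear group has a solvable
normal subgroup with locally finite quotient.

It follows that an amenable normal subgroup $S$ of a finitely generated linear
group $L$ is virtually solvable, in any characteristic. Indeed, let $S_0$ be
the largest solvable normal subgroup of $S$, and let bars denote Zariski
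closures. The image of $S$ in $\overline L/\overline{S_0}$ is a torsion
subgroup of a finitely generated linear group. It is therefore virtually
unipotent \cite[Chapter~4]{Weh73}, and $\overline{S_0}$ is solvable.

\begin{lemma}\label{lem:linear}
Let $N\leq\GL_d(k)$ have trivial amenable radical. There is a finitely
generated $L\leq N$ such that every group $H$ with $L\leq H\leq N$ is
$C^*$--simple.
\end{lemma}
\begin{proof}
We may assume that $k$ is algebraically closed. Choose a finitely generated
$L\leq N$ with $\dim\overline L$ maximal. Let $\mathbf M$ be the identity
component of $\overline L$, and let $\mathbf R$ be its solvable radical. For
every finitely generated $L_1$ with $L\leq L_1\leq N$, the identity component
of $\overline{L_1}$ is again $\mathbf M$. Hence $N$ normalizes $\mathbf M$ and
$\mathbf R$, and $N/(N\cap\mathbf M)$ is locally finite.

Let $Z\triangleleft N$ be the kernel of the conjugation action on
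$\mathbf M/\mathbf R$. Then $(Z\cap\mathbf M)'\subseteq\mathbf R$, and
$Z/(Z\cap\mathbf M)$ is locally finite. So $Z$ is amenable, and therefore
trivial.

Let $L\leq H\leq N$ and $r\in\Rad(H)$. Put $L_1=\langle L,r\rangle$ and
$S=L_1\cap\Rad(H)$. Since $S$ is virtually solvable, the identity component
$\overline S^\circ$ is a connected solvable normal subgroup of
$\overline{L_1}$. It thus lies in $\mathbf R$. The connected group $\mathbf M$
acts trivially on the finite group $\overline S/\overline S^\circ$, so
$[r,\mathbf M]\subseteq\mathbf R$. Hence $r\in Z=\{e\}$. Thus $\Rad(H)$ is
trivial, and (R2) applies.
\end{proof}

Statements of the following kind go back to Hartley and Zalesski\u\i\
\cite{HZ93}. We derive the form we need from Gluck's character estimates.

\begin{lemma}\label{lem:amenable}
Let $\Gamma$ be an infinite simple amenable linear group.
\begin{enumerate}
\item The only nonzero proper closed ideal of $C_r^*(\Gamma)$ is the kernel $I$
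of the trivial representation.
\item If $H$ is a proper subgroup and $F\subseteq\Gamma\setminus\{e\}$ is
finite, then some conjugate of $H$ is disjoint from $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Tits alternative, $\Gamma$ is locally finite. The classification of
simple periodic linear groups, due to Belyaev, Borovik, Hartley--Shute and
Thomas (see \cite{Tho83}), shows that $\Gamma$ is an increasing union of finite
simple groups $G_i$ of one Lie type, over fields whose sizes tend to infinity.
By \cite{Glu95} there are $\varepsilon_i\to0$ such that
$|\chi(g)|\leq\varepsilon_i\dim V$ whenever $\chi$ is the trace of a nontrivial
irreducible representation $V$ of $G_i$ and $g\in G_i\setminus\{e\}$.

(1) Let $\sigma$ be a unital representation of $C_r^*(\Gamma)$ in which
$\Gamma$ acts nontrivially. For large $i$ it contains a nontrivial irreducible
$G_i$--subspace $V_i$. Compressing to $V_i$ and taking the normalized trace
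gives states that vanish on $\ker\sigma$ and converge weak-* to $\tau_0$. Since
$\tau_0$ is faithful, $\ker\sigma=0$.

(2) The subgroup $H$ has infinite index, so $n_i=[G_i:G_i\cap H]\to\infty$.
The permutation representation on $G_i/(G_i\cap H)$ contains the trivial
representation once. Hence a nontrivial element of $G_i$ fixes at most
$1+\varepsilon_in_i$ of the $n_i$ points. For large $i$, some point is
therefore fixed by no element of $F$.
\end{proof}

\subsection{A norm estimate}
The last lemma is used only for Theorem~\ref{thm:general}(c). It combines the
boundary argument of \cite{Haa16,Ken20} with Herz's majorization principle.

\begin{lemma}\label{lem:herz}
Let $\Sigma$ be a nonempty weak-* closed conjugation-invariant set of states on
$C_r^*(H)$. Let $v,w$ be weights on $H$, and suppose that
$\sum_hw(h)|\omega(\lambda(h))|\geq c$ for all $\omega\in\Sigma$. Then
$\|\lambda(v+w)\|\geq\|\lambda(v)\|+c$.
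\end{lemma}
\begin{proof}
The action of $H$ on its Furstenberg boundary $\partial_FH$ is strongly
proximal and has amenable stabilizers \cite[\S2]{BKKO17}. Extend a state in
$\Sigma$ to $C(\partial_FH)\rtimes_rH$. By strong proximality, some weak-*
limit $\omega$ of its conjugates restricts to a point mass $\delta_x$ on
$C(\partial_FH)$. The restriction of $\omega$ to $C_r^*(H)$ lies in $\Sigma$.
Since $C(\partial_FH)$ is in the multiplicative domain of $\omega$, we have
$f(x)\omega(\lambda(h))=f(hx)\omega(\lambda(h))$ for all $f\in C(\partial_FH)$.
So $\omega(\lambda(h))=0$ unless $h$ lies in the stabilizer $D$ of $x$.
Applying the hypothesis to the conjugates of $\omega$ gives
\[
 \sum_{h\in tDt^{-1}}w(h)\geq c\qquad\text{for all }t\in H.
\]

Let $\eta\in\ell^2(H)$ be a nonnegative unit vector. Define a unit vector
$\zeta\in\ell^2(H/D)$ by $\zeta(tD)=\|\eta|_{tD}\|_2$. The Cauchy--Schwarz
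inequality on each coset gives
$\langle\lambda_{H/D}(v)\zeta,\zeta\rangle\geq\langle\lambda(v)\eta,\eta\rangle$.
The matrix of $\lambda_{H/D}(w)$ is nonnegative, and its diagonal entries are
at least $c$. Hence $\langle\lambda_{H/D}(w)\zeta,\zeta\rangle\geq c$. Since
$D$ is amenable,
\[
 \|\lambda(v+w)\|\geq\|\lambda_{H/D}(v+w)\|
 \geq\langle\lambda(v)\eta,\eta\rangle+c.
\]
The supremum of $\langle\lambda(v)\eta,\eta\rangle$ over such $\eta$ is
$\|\lambda(v)\|$, because $\lambda(v)$ is self-adjoint with nonnegative
entries.
\end{proof}

\section{Proof of the main results}
We start with invariant subfactors. The splitting of $\lambda(g)$ into two
commuting unitaries used below is a standard step; see \cite{CDS23,DJ24}.

\begin{lemma}\label{lem:subfactor}
Suppose that $\Rad(\Gamma)=\{e\}$, or that $\Gamma$ is infinite and simple.
Then every invariant subfactor $P\subseteq L(\Gamma)$ equals $L(N)$ for some
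$N\triangleleft\Gamma$.
\end{lemma}
\begin{proof}
Let $Q$ be the relative commutant of $P$ in $L(\Gamma)$, and let $E_P,E_Q$ be
the trace-preserving conditional expectations. Put
$\phi(g)=\|E_P(\lambda(g))\|_2^2$ and $\psi(g)=\|E_Q(\lambda(g))\|_2^2$. These
are characters \cite[Proposition~3.2]{JZ24}. Indeed, they are conjugation
invariant because $P$ and $Q$ are invariant. Moreover
$\phi(g^{-1}h)=\operatorname{Tr}(e_ge_h)$ in the basic construction for $P$,
where $e_g$ is the conjugate of the Jones projection by $\lambda(g)$, and
likewise for $\psi$. We have $\Supp(P)=\{\phi\neq0\}$ and
$\Supp(Q)=\{\psi\neq0\}$. Hence $P\subseteq L(N_\phi)$ and
$Q\subseteq L(N_\psi)$.

Since $P$ is a factor, $E_P(q)=\tau_0(q)$ for $q\in Q$. Consequently
$\tau_0(pq)=\tau_0(p)\tau_0(q)$ and $E_Q(p)=\tau_0(p)$ for $p\in P$.

Let $g\neq e$, and suppose that $x=E_P(\lambda(g))$ is nonzero. We have
$xp=\alpha_g(p)x$ for all $p\in P$, so $x^*x$ and $xx^*$ are central in $P$.
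Thus $x$ is a multiple of a unitary $u\in P$, and $q=u^*\lambda(g)$ lies in
$Q$. From $x=\tau_0(q)u$ we get $\tau_0(q)\neq0$. Since
$0=\tau_0(\lambda(g))=\tau_0(u)\tau_0(q)$, it follows that
$E_Q(\lambda(g))=\tau_0(u)q=0$. Hence $\phi\psi=\delta_e$.

By Proposition~\ref{prop:characters}, $N_\phi\cap N_\psi=\{e\}$. The element
$q=u^*\lambda(g)$ above lies in $L(N_\phi)\cap L(N_\psi)=\CC$. So
$\lambda(g)\in P$ for every $g\in\Supp(P)$, and $P=L(N_\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isr}]
The centre of an invariant von Neumann subalgebra is invariant and amenable. By
(R3) it is trivial, so Lemma~\ref{lem:subfactor} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Theorem~\ref{thm:isr} gives $A''=L(N)$, and hence $A=E_N(A)\subseteq C_r^*(N)$.
The group $N$ is $C^*$--simple by (R1). Proposition~\ref{prop:strategy} now
gives (a) and the first assertion of (b).

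\smallskip\noindent
\textit{Step-1: the three classes in (b).}
Let $H\leq N$ be ubiquitous. If $N$ is finitely generated, then $H$ contains a
conjugate of a generating set, so $H=N$. If $N$ is linear, then a conjugate of
$H$ contains the group $L$ of Lemma~\ref{lem:linear}, so $H$ is $C^*$--simple.

Suppose that $N$ is inner $C^*$--selfless. This means that $N$ is nontrivial
and that the diagonal embedding of $C_r^*(N)$ in some norm ultrapower extends to
an embedding $C_r^*(N*\langle s\rangle)\to C_r^*(N)^{\mathcal U}$ sending
$\lambda(s)$ to $(\lambda(g_i))_i$, where $\langle s\rangle\cong\Z$ and
$g_i\in N$. We argue as in \cite[Lemma~3.3]{AKP26}. Some finite subset of
$N\setminus\{e\}$ meets every conjugate of $H$. So there are $f,f'\neq e$ such
that $(g_ifg_i^{-1})(g_i^2f'g_i^{-2})\in H$ for $\mathcal U$--almost all $i$.
The element $\tilde s=(sfs^{-1})(s^2f's^{-2})$ has infinite order and is free
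from $N$. Restricting the embedding to $C_r^*(H*\langle\tilde s\rangle)$ shows
that $H$ is inner $C^*$--selfless. In particular it is $C^*$--simple
\cite{AKP26}.

\smallskip\noindent
\textit{Step-2: case (c).}
Let $a\in A$ be such that $L=\langle\Supp(a)\rangle$ is finitely generated. We
show that $L\leq H_\pi$ for every $\pi$. In case (c) such subgroups $L$
generate $N$. So this gives $H_\pi=N$ for every $\pi$, and
Proposition~\ref{prop:strategy} finishes the proof.

Suppose that some $H_\pi$ does not contain $L$. Choose a finite generating set
$F\subseteq\Supp(a)$ of $L$, and take $w$ from Lemma~\ref{lem:weight}. We prove
by induction on $n\geq0$ that
\begin{equation}\label{eq:lower}
 \|\lambda(w_{t_1}+\cdots+w_{t_n})\|\geq n
 \qquad\text{for all }t_1,\ldots,t_n\in N.
\end{equation}
The case $n=0$ is trivial. For $n\geq1$, the conjugation invariance of the
family $(H_\pi)$ lets us choose $\pi$ such that $H=H_\pi$ does not contain
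$t_1Lt_1^{-1}$. Let $J=\{i:t_iFt_i^{-1}\not\subseteq H\}$, so that $1\in J$.
Put
\[
 v=\sum_{i\notin J}w_{t_i},\qquad \tilde w=1_H\sum_{i\in J}w_{t_i}.
\]
Since $w$ is supported in $L=\langle F\rangle$, the weight $v$ is supported in
$H$. By induction, $\|\lambda(v)\|\geq n-|J|$. By Lemma~\ref{lem:weight}, the
weight $\tilde w$ satisfies the hypothesis of Lemma~\ref{lem:herz} with
$\Sigma=\Sigma_\pi$ and $c=|J|$. Hence $\|\lambda(v+\tilde w)\|\geq n$. As
$\lambda(v+\tilde w)=E_H(\lambda(\sum_iw_{t_i}))$, this proves
\eqref{eq:lower}. But $w(e)=0$, so \eqref{eq:lower} contradicts Powers
averaging.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sums}]
In a finitely generated simple or just infinite group, all normal subgroups are
finitely generated. So the second assertion follows from
Theorem~\ref{thm:general}(b).

Let $\Gamma=\bigoplus_i\Gamma_i$, where each $\Gamma_i$ is $C^*$--simple and
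has the $C^*$--ISR property. Direct sums of $C^*$--simple groups are
$C^*$--simple. Let $A\subseteq C_r^*(\Gamma)$ be invariant. As before,
$A''=L(N)$ and $A\subseteq C_r^*(N)$ for some $N\triangleleft\Gamma$. Powers
averaging in $\bigoplus_{j\neq i}\Gamma_j$, applied to finitely supported
approximations of an element of $A$, shows that $E_{\Gamma_i}(A)\subseteq A$.
Thus $A\cap C_r^*(\Gamma_i)$ is a $\Gamma_i$--invariant subalgebra with support
$N\cap\Gamma_i$, and it equals $C_r^*(N\cap\Gamma_i)$ by hypothesis. So the
normal subgroup $K=\bigoplus_i(N\cap\Gamma_i)$ acts on $A$ by inner
automorphisms, and lies in every $H_\pi$.

The group $K$ is $C^*$--simple by (R1), so its centre is trivial. The normal
subgroup $C=C_N(K)$ of $\Gamma$ satisfies
$[C,\Gamma_i]\subseteq C\cap\Gamma_i\subseteq C\cap K=\{e\}$ for all $i$. Hence
$C$ is central in $\Gamma$, and so trivial. By (R1) every $H_\pi$ is
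$C^*$--simple, and Proposition~\ref{prop:strategy} gives $A=C_r^*(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity follows from \cite[Theorem~1.4]{AJ25}, quoted in the introduction. If
$\Rad(\Gamma)=\{e\}$, then $\Gamma$ is $C^*$--simple by (R2), and
Theorem~\ref{thm:general}(b) applies to every invariant subalgebra. It remains
to treat an infinite simple amenable linear group $\Gamma$. Let $A\neq\CC$ be
invariant. We use Lemma~\ref{lem:rho} with $N=\Gamma$.

\smallskip\noindent
\textit{Step-1: $H_\pi=\Gamma$ for every $\pi$.}
Otherwise Lemma~\ref{lem:amenable}(2) gives irreducible representations $\pi_j$
such that each $g\neq e$ lies in only finitely many of the groups
$H_j=H_{\pi_j}$. Then $\|E_{H_j}(b)-\tau_0(b)\|\to0$ for every
$b\in C_r^*(\Gamma)$. Each map $\rho_{\pi_j}\circ E_{H_j}$ is multiplicative on
$A$, so $\tau_0$ is multiplicative on $A$. Since $\tau_0$ is faithful, this
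forces $A=\CC$, a contradiction.

\smallskip\noindent
\textit{Step-2: $A=C_r^*(\Gamma)$.}
Put $A_0=A\cap I$, a nonzero invariant ideal of codimension one in $A$. By
Step-1 and Lemma~\ref{lem:amenable}(1), each primitive ideal
$\ker\pi=A\cap\ker\rho_\pi$ of $A$ is $0$ or $A_0$. Hence $A_0$ is simple. Its
irreducible representations extend to $A$, so every $\alpha_g$ fixes each of
them up to equivalence. Kishimoto proved that an automorphism of a separable
simple $C^*$--algebra with this property is implemented by a multiplier unitary
\cite[\S2]{Kis81}. So $\alpha_g|_{A_0}=\Ad v_g$ for a unitary $v_g\in M(A_0)$.

The unit of the weak closure of $A_0$ is a nonzero $\Gamma$--fixed projection
in the factor $L(\Gamma)$, so it equals $1$. We may therefore regard $M(A_0)$
as a subalgebra of $P=A''$. Thus $\Gamma$ acts on $P$ by inner automorphisms.
It fixes the centre of $P$ pointwise, so $P$ is a factor. By
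Lemma~\ref{lem:subfactor} and the simplicity of $\Gamma$, we have
$P=L(\Gamma)$. Hence $v_g^*\lambda(g)$ is a scalar, and $\lambda(g)$ is a
multiplier of $A_0$ for every $g$. So $A_0$ is a nonzero proper ideal of
$C_r^*(\Gamma)$. It follows that $A_0=I$ and $A=C_r^*(\Gamma)$.
\end{proof}

\begin{remark}\label{rem:open}
By Theorem~\ref{thm:general}(a) and (R1), a $C^*$--simple group has the
$C^*$--ISR property exactly when all its invariant $C^*$--subalgebras are
simple. We have not proved that this always holds. The hypothesis in (b) is not
automatic. Let $N$ be the $C^*$--simple group
$(\bigoplus_{\mathbb N}F_2)\rtimes S_\infty$, where $F_2$ is free of rank two
and $S_\infty$ is the finitary symmetric group. Let $N_1$ be the subgroup of
elements supported away from the first coordinate, and let $\Z$ be a cyclic
subgroup of the first copy of $F_2$. Then $\Z\times N_1$ is ubiquitous in $N$
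and has nontrivial centre.
\end{remark}

\end{document}
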